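# Subquadratic-time learning of graphical models by score matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** The graph of an Ising model on $d$ variables can be learned from $O(\log d)$ observations at any temperature, yet the standard algorithms spend time of order $d^2$ on this nearly linear amount of data. A much smaller exponent is known for the light bulb problem, which is the special case of a graph with one edge. This paper attains the same exponent in general. For every $\eta>0$, all Ising models of bounded width can be learned from $O(\log d)$ observations in time $O(d^{2\omega/3+\eta})$, where $\omega$ is the exponent of matrix multiplication, and in particular in time $O(d^{1.582})$. No correlation decay or incoherence is assumed. The same exponent is obtained for Gaussian and nonparametric pairwise models, and the exponent $k\omega/3+\eta$ for interactions of order $k$. The method fits the score functions of all nodes simultaneously and then thresholds their derivatives.

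*Keywords:* Conditional independence, fast matrix multiplication, Ising model, light bulb problem, score matching

## 1 Introduction

Recovering a conditional independence graph from data is a basic task in statistics and learning theory. For Ising models of bounded degree, Bresler (2015) showed that $O(\log d)$ observations and $O(d^2\log d)$ time suffice at any temperature. Later work greatly improved the sample size and replaced the degree bound by a bound on the width, that is, the total interaction strength at a node (Vuffray et al., 2016; Klivans and Meka, 2017; Wu et al., 2019). All these algorithms examine every pair of variables. Their running time is therefore at least $d^2$, and it becomes $d^k$ for interactions of order $k$ (Klivans and Meka, 2017; Hamilton et al., 2017). The quadratic cost persists in recent work on spin glasses (Chandrasekaran and Klivans, 2024) and on learning from dynamics (Gaitonde et al., 2025), as well as in the usual Gaussian estimators (Meinshausen and Bühlmann, 2006; Cai et al., 2011).

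As Bresler (2015) pointed out, the natural benchmark is the light bulb problem of L. Valiant (1988), which asks for one correlated pair among otherwise independent signs. G. Valiant (2015) solved it in time $O(d^{1.62})$. Karppa et al. (2018) reached $d^{2\omega/3+\eta}$; see also Alman (2019) and Alman and Zhang (2023). These algorithms need all but a few pairs to be nearly uncorrelated. In an Ising model at low temperature, all pairs may be strongly correlated, and a large correlation need not indicate an edge. To our knowledge, it has remained open whether general Ising models can be learned with an exponent bounded away from two. Greedy regression can be accelerated by hashing (Dhillon et al., 2011; Xu et al., 2021), but the saving in the exponent vanishes as the correlations to be detected become weak. The subquadratic reconstruction method of Peixoto (2024) has no worst-case guarantee.

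This paper settles the question, with the exponent of the light bulb problem. The starting point is the approach of Wang et al. (2025) to network-linked data. They fit the score function by score matching (Hyvärinen, 2005) in a space induced by a product kernel, and read the graph from the derivatives of the fitted score. We use the same plan for a computational purpose. Along a product feature, the derivative of the score matching objective is a correlation between a residual attached to one node and functions of single other nodes. While the fit is poor, some such correlation is large. On the other hand, any feature with a much smaller correlation improves the fit, whether or not it corresponds to an edge. This gap is what a light bulb algorithm needs. Spurious features become harmless, because thresholding the derivatives removes them at the end.

We prove that the resulting algorithm recovers the graph in time $d^{k\omega/3+\eta}$, up to factors polynomial in a sample size that is logarithmic in $d$. The result covers binary, Gaussian and smooth nonparametric models. Its main technical component is a correlation search that answers all nodes at once, however many pairs are correlated.

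Several ingredients are borrowed. Amplifying correlations by taking powers and summing over groups is due to G. Valiant (2015), and computing the group sums by a second matrix product is due to Karppa et al. (2018). Searches with two thresholds were studied by Ahle et al. (2016). We also use bitwise decoding of large entries, as in Pagh (2013), and color coding (Alon et al., 1995). The outer loop is the stagewise Lasso of Zhao and Yu (2007) with a weak selection rule in the spirit of Temlyakov (2000). Earlier uses of scores or log-density Hessians for graph estimation include Sun et al. (2015), Lin et al. (2016) and Baptista et al. (2024), and recent finite-sample bounds appear in Smedira et al. (2026).

Section 2 describes the models, and Section 3 develops the algorithm. Section 4 states the guarantees and specializes them to the Ising model. Section 5 closes with a short discussion. All proofs are in the Appendix.

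**Notations.** Let $[d]=\{1,\dots,d\}$. We write $\mathbb E_n$ for the average over the observations and $\|f\|=\{\mathbb Ef(X)^2\}^{1/2}$. For every $\gamma>0$, two $m\times m$ matrices can be multiplied in $O(m^{\omega+\gamma})$ operations, where $2\le\omega<2.372$ (Alman et al., 2025). Time counts arithmetic operations, comparisons, random draws and evaluations of elementary functions. Constants in time bounds may depend on $k$ and $\eta$.

## 2 Graphical models and their scores

Suppose $x^{(1)},\dots,x^{(n)}$ are independent copies of $X=(X_1,\dots,X_d)$, where $d\ge2$ and $X$ has a positive density $p$. Fix an interaction order $k\ge2$. We consider three models.

**Model I (binary).** Here $X\in\{-1,1\}^d$ and
$$\log p(x)=\sum_{1\le|S|\le k}\theta_S\prod_{l\in S}x_l+\text{const}.$$
The derivative $\partial_jf$ is half the difference between the values of $f$ at $x_j=1$ and $x_j=-1$. The Ising model is the case $k=2$.

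**Model II (Gaussian).** Here $X\sim N(0,\Theta^{-1})$ and $k=2$.

**Model III (nonparametric).** Here $X$ lies on the torus $[0,2\pi)^d$. Let $b_0=1$, and let $b_m(u)=\cos mu$ and $b_{-m}(u)=\sin mu$ for $m\ge1$, so that $b_m'=-mb_{-m}$ for all $m\in\mathbb Z$. With $\phi_r(x)=\prod_lb_{r_l}(x_l)$,
$$\log p(x)=\sum_r\theta_r\phi_r(x),\qquad \sum_r\|r\|_\infty^2|\theta_r|<\infty,$$
where $r$ ranges over the vectors in $\mathbb Z^d$ with at most $k$ nonzero entries.

In each model, the score of node $j$ is $s_j=\partial_j\log p$. The variables $X_j$ and $X_l$ are independent given the others exactly when $\partial_ls_j$ vanishes identically. The edge set is therefore
$$\mathcal E=\{(j,l):j<l,\ \Omega_{jl}>0\},\qquad \Omega_{jl}=\mathbb E|\partial_ls_j(X)|. \tag{1}$$
This is a first-moment version of the edge strength used by Wang et al. (2025). It equals $|\theta_{jl}|$ in the Ising model and $|\Theta_{jl}|$ in the Gaussian model.

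## 3 Estimation

We first fit sparse approximations $\widehat s_j$ to all the scores, and then substitute them into (1).

### 3.1 Score matching over product dictionaries

Each node $j$ has a dictionary $\mathcal D_j$ of linearly independent features.

- In Model I, it consists of the multilinear monomials of degree at most $k-1$ that do not involve $x_j$, including the constant.
- In Model II, it is $\{x_1,\dots,x_d\}$.
- In Model III, it consists of the $\phi_r$ above with $r_j\ne0$ and $\|r\|_\infty\le M$, for a truncation level $M$.

We set $M=1$ in Models I and II. For $f=\sum_{\phi\in\mathcal D_j}w_\phi\phi$, let $\|f\|_1=\sum_\phi|w_\phi|$.

Let $\Psi(u)=\log\cosh u$ in Model I and $\Psi(u)=u^2/2$ otherwise, and define
$$J_j(f)=\mathbb E\big[\Psi(f)-\Psi(s_j)-\Psi'(s_j)(f-s_j)\big]\ge0 .$$
In the continuous models, this is one coordinate of the Fisher divergence. In the binary model, it is the excess pseudolikelihood loss of Besag (1975). Its derivative at $f$ in the direction $\phi$ is
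$$g_j(f,\phi)=\mathbb E\big[\{\Psi'(f)-\Psi'(s_j)\}\phi\big].$$

**Lemma 1.** *For $f\in\operatorname{span}\mathcal D_j$ and $\phi\in\mathcal D_j$,*
$$g_j(f,\phi)=\begin{cases}\mathbb E[(\tanh f-X_j)\phi]&\text{in Model I},\\ \mathbb E[f\phi+\partial_j\phi]&\text{in Models II and III}.\end{cases}$$

Lemma 1 removes the unknown score from the derivative. Let $\widehat g_j(f,\phi)$ be its right side with $\mathbb E_n$ in place of $\mathbb E$. Since the features are products, in Models I and III this statistic has the respective forms
$$\mathbb E_n\Big[\{\tanh f-x_j\}\prod_{l\in S}x_l\Big],\qquad \mathbb E_n\Big[\{f\,b_{r_j}(x_j)+b_{r_j}'(x_j)\}\prod_{l\ne j}b_{r_l}(x_l)\Big]. \tag{2}$$
We call the factor in braces a *residual* of node $j$. The other factors are taken from one list of univariate functions that is common to all nodes. This allows the nodes to share their computation.

### 3.2 Efficient algorithm

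Consider a random real array $U=(U_{a,l})_{a\in[k],\,l\in[N]}$ with $N\geq2$. For $t\in[N]^k$, put
$$U(t)=\prod_{a=1}^kU_{a,t_a},\qquad c(t)=\mathbb EU(t).$$
We call $t_1$ the *query* of $t$.

**Lemma 2.** *For every $\eta\in(0,1)$ there is an integer $1\le\kappa=O_k(\eta^{-2})$ with the following property. Suppose that $U$ can be sampled in time $O(nN)$, that each $c(t)$ can be computed in time $O(n)$, and that $\mathbb EU(t)^2\le1$ for all $t$. Given $\alpha,\delta\in(0,1/2]$, a randomized algorithm runs in time*
$$N^{k\omega/3+\eta}\operatorname{poly}\big(n,\alpha^{-\kappa},\log(N/\delta)\big)$$
*and returns at most one tuple for each query. Every returned tuple satisfies $|c(t)|\ge\alpha^\kappa$. With probability at least $1-\delta$, a tuple is returned for every query $q$ with $\max_{t:\,t_1=q}|c(t)|\ge\alpha$. The degree of the polynomial depends only on $k$.*

Lemma 2 puts no limit on the number of large correlations. This is essential at low temperature, where there can be $N^k$ of them.

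The learning algorithm has tuning parameters $\rho$, $\Lambda$ and $T$, and uses the threshold $\tau=\Lambda(\rho/\Lambda)^\kappa$. It starts with $f_j=0$ and all nodes active, and repeats the following round $T$ times.

1. *Backward selection.* If an active node $j$ has a coefficient $w_\phi$ in $f_j$ with $w_\phi\widehat g_j(f_j,\phi)>0$, it selects one such $\phi$.
2. *Forward selection.* The other active nodes jointly run the search below. A node that finds some $\phi$ with $|\widehat g_j(f_j,\phi)|\ge\tau$ selects one. A node that finds none becomes permanently inactive.
3. *Update.* Each node that selected a feature $\phi$ replaces $f_j$ by $f_j-\frac\tau2\operatorname{sign}\{\widehat g_j(f_j,\phi)\}\phi$.

For the search, give the nodes independent uniform colors in $[k]$ and form an array $U$ as follows.

- In Models I and III, row 1 lists the residuals of the searching nodes of color 1, divided by $\Lambda$. Row $a\ge2$ lists the constant 1 and the univariate factors of the nodes $l$ of color $a$. These are $x_l$ in Model I and $b_m(x_l)$, $1\le|m|\le M$, in Model III. All entries are evaluated at one observation, drawn uniformly from the sample.
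- In Model II, let $\bar x=n^{-1/2}\sum_i\xi_ix^{(i)}$ with independent uniform signs $\xi_i$. Row 1 lists $f_j(\bar x)/\Lambda$ for the searching nodes $j$ of color 1. Row 2 lists $\bar x_l$ for the nodes $l$ of color 2. Each node $j$ checks its own feature $x_j$ directly.

Pad the rows with zeros to length $N=3dM$. Given the data and the colors, every nonzero $c(t)$ equals $\widehat g_j(f_j,\phi)/\Lambda$, where $j$ is the node of the query and $\phi\in\mathcal D_j$ is determined by $t$. For a target failure probability $\delta$, use $I=\lceil k^k\log(4dT/\delta)\rceil$ independent colorings. Apply Lemma 2 to each, with $\alpha=\rho/\Lambda$ and failure probability $\delta/(4TI)$.

Let $\widehat s_j$ be the final $f_j$. For an accuracy $\varepsilon$, the output is
$$\widehat\Omega_{jl}=\mathbb E_n|\partial_l\widehat s_j|,\qquad \widehat{\mathcal E}=\{(j,l):j<l,\ \widehat\Omega_{jl}>\varepsilon\}.$$
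Since $\widehat s_j$ involves at most $kT$ variables, at most $kTd$ entries of $\widehat\Omega$ are nonzero. Only those entries are computed and stored.

## 4 Theoretical guarantees

This section bounds the running time and the statistical error of the algorithm under one assumption.

**Assumption 1.** For a known $\lambda\ge1$ and every $j\in[d]$:

- in Model I, $\sum_{S\ni j}|\theta_S|\le\lambda$;
- in Model II, $\sum_l|\Theta_{jl}|\le\lambda$ and $\operatorname{Var}(X_j)\le1$;
- in Model III, $\sum_{r:\,r_j\ne0}\|r\|_\infty^3|\theta_r|\le\lambda$.

The first condition is the bounded width of Klivans and Meka (2017). Since $\lambda$ is arbitrary, it allows every temperature. The second is of the type used by Cai et al. (2011), and it permits a covariance eigenvalue of order $d$. By the Cauchy–Schwarz inequality, the third holds whenever the potentials involving each node have a bounded sum of Sobolev norms of some fixed order above $3+k/2$. None of the conditions restricts the degrees of the graph.

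Given $\varepsilon\in(0,1)$, define $M$, $A$ and $\Gamma$ by the following table.

| | $M$ | $A$ | $\Gamma$ |
|---|---|---|---|
| Model I | $1$ | $8e^{3\lambda}$ | $e^\lambda/\varepsilon$ |
| Model II | $1$ | $2\lambda$ | $2\lambda/\varepsilon$ |
| Model III | $\lceil8\lambda e^{2\lambda}/\varepsilon\rceil$ | $2Me^{2\lambda}$ | $e^\lambda/\varepsilon$ |

The algorithm is run with
$$\rho=\frac{\varepsilon^2}{16\lambda A^2},\qquad\Lambda=6\lambda M,\qquad T=\lfloor8\lambda^2/\tau^2\rfloor+1. \tag{3}$$

**Theorem 1.** *Let Assumption 1 hold, and let $\eta\in(0,1)$ and $\delta\in(0,1/2)$. There are constants $C=O_k(\eta^{-2})$ and $c_k$, the latter depending only on $k$, such that the following holds for $n\ge\Gamma^C\log(d/\delta)$. The algorithm runs in time*
$$O\big(d^{k\omega/3+\eta}\,n^{c_k}\big),$$
*and with probability at least $1-\delta$,*
$$\max_j\mathbb E|\widehat s_j-s_j|\le\frac\varepsilon2,\qquad\max_{j\ne l}\mathbb E|\partial_l\widehat s_j-\partial_ls_j|\le\frac\varepsilon2 .$$
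*The expectations are over an independent copy of $X$.*

The exponent of $d$ in Theorem 1 depends on neither the width nor the accuracy. For fixed $k$ and $\eta$, the sample size is $e^{O(\lambda)}\varepsilon^{-O(1)}\log(d/\delta)$. For Ising models, both the logarithm of $d$ and an exponential dependence on the width are necessary (Santhanam and Wainwright, 2012).

**Theorem 2.** *In the setting of Theorem 1, with probability at least $1-\delta$,*
$$\max_{j\ne l}|\widehat\Omega_{jl}-\Omega_{jl}|\le\varepsilon .$$

Theorem 2 covers every pair, including those that the algorithm never examined individually. It does not require a minimum signal strength. If there is one, thresholding recovers the graph.

**Theorem 3.** *In the setting of Theorem 1, suppose also that $\Omega_{jl}>2\varepsilon$ for all $(j,l)\in\mathcal E$. Then $\mathbb P(\widehat{\mathcal E}=\mathcal E)\ge1-\delta$.*

### 4.1 A theoretical example

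Consider an Ising model, and fix $\lambda$ and $\varepsilon$. Here $\partial_ls_j=\theta_{jl}$, so Theorem 1 estimates the couplings themselves. Take $\delta=1/(2d)$ and $\eta=10^{-4}$. Then all couplings are estimated within $\varepsilon$ from $O(\log d)$ observations in time $O(d^{1.582})$. In particular, this covers the bounded-degree models of Bresler (2015), whose fields are bounded and whose nonzero couplings are bounded above and below in absolute value.

For instance, put $\theta_{jl}=2/d$ for all pairs, with no external field, and add 1 along an unknown perfect matching. The width is at most 3. The background is a Curie–Weiss model in its ordered phase, so all pairs are strongly correlated and the usual light bulb guarantees do not apply. For $d>8$, Theorem 2 with $\varepsilon=1/4$ identifies the matching as the set of pairs with $\widehat\Omega_{jl}>1/2$.

For general $k$ in Model I, suppose that $|\theta_S|\ge\theta_{\min}$ whenever $S$ is maximal under inclusion among the sets with nonzero coefficient. Every edge $(j,l)$ lies in such a set $S$, and differentiating $\log p$ in all variables of $S$ gives the constant $\theta_S$. Repeated use of inequality (9) below yields
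$$\Omega_{jl}\ge e^{-2\lambda(k-2)}\theta_{\min}.$$
For fixed $\lambda$ and $\theta_{\min}$, Theorem 3 therefore recovers the graph in time $O(d^{0.791k})$.

Conversely, the model $p(x)\propto\exp(\theta\prod_{l\in S}x_l)$ with $|S|=k$ is the law of the positively labeled examples of a noisy $k$-sparse parity. For $k=2$, it is the light bulb problem. An exponent below $k\omega/3$ in Theorem 3 would thus give the same improvement for these problems. We know of no such algorithm that works at every constant noise level.

## 5 Summary

This paper showed that graphical models of bounded width can be learned with the time exponent known for finding a single interaction among otherwise independent variables. Score matching over product features turns each round of fitting into one joint correlation search. That search may return much weaker correlations than the best ones, which is what allows it to be fast.

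The result concerns asymptotic running time and has three limitations. It relies on fast matrix multiplication, although Strassen's algorithm already gives an exponent below $1.88$ for pairwise models. The constant $C$ is large, so the sample size depends less favorably on $\lambda$ and $\varepsilon$ than it does for the quadratic-time methods. Finally, we prove no unconditional lower bound, and nearly linear time would require a corresponding advance on the light bulb problem.

## Appendix

### A.1 Proof of Lemma 1

In Model I, $\mathbb E[X_j\mid X_{-j}]=\tanh s_j$, and $\phi$ does not depend on $x_j$. Hence $\mathbb E[\phi\tanh s_j]=\mathbb E[\phi X_j]$.

In Models II and III, integration by parts gives $\mathbb E[s_j\phi]=\int\phi\,\partial_jp=-\mathbb E\partial_j\phi$. There is no boundary term, by Gaussian decay or by periodicity. ∎

### A.2 Proof of Lemma 2

Let $K$ be a positive integer, to be chosen at the end, and put $\kappa=(K+1)^2$. In this proof, $\widetilde O$ hides a factor $N^{O_k(1/K)}\operatorname{poly}(n,\alpha^{-\kappa},\log(N/\delta))$. The phrase "with high probability" means with probability at least $1-\delta/5$. The conclusion will rest on at most five such events. Every tuple is checked directly before it is returned, and the algorithm is stopped if it exceeds its time bound.

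**Step 1: Amplification.** Given $\beta\in[\alpha^{K+1},1/2]$, call $t$ *heavy* if $|c(t)|\ge\beta$ and *light* if $|c(t)|<\beta^{K+1}$. For a number $W\ge1$, let $h$ be the least positive integer with $\beta^{2Kh}\le1/W$. Put $\mu=\beta^h$ and $L=\lceil W/\mu^2\rceil$. Minimality of $h$ gives $\mu\ge\beta W^{-1/(2K)}$, so
$$h\le1+\log_2W,\qquad W\le L\le2\beta^{-2}W^{1+1/K}.$$
We will always have $W=O(N^k)$, and hence $L=\widetilde O(W)$.

Let $Y^1,\dots,Y^L$ be independent arrays, each the entrywise product of $h$ independent copies of $U$. Drawing them takes time $\widetilde O(WN)$. Define
$$e(t)=\frac1L\sum_{r=1}^LY^r(t).$$
This variable has mean $c(t)^h$ and variance at most $1/L\le\mu^2/W$. It follows that
$$\mathbb Ee(t)^2\le\frac{2\mu^2}W\ \text{ for light }t,\qquad\mathbb P\{|e(t)|<\mu/2\}\le\frac4W\ \text{ for heavy }t. \tag{4}$$

**Step 2: Block search.** Partition the indices of each row into buckets, using singletons in row 1. A *cell* $z=z_1\times\dots\times z_k$ is a product of buckets, so all its tuples have the same query. Suppose that every cell has at most $G$ tuples. Take $W=2^{k+5}G$, draw independent uniform signs $\sigma_{a,l}$, and put $\sigma(t)=\prod_a\sigma_{a,t_a}$. Define
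$$F(z)=\sum_{t\in z}\sigma(t)e(t)=\frac1L\sum_{r=1}^L\prod_{a=1}^k\Big(\sum_{l\in z_a}\sigma_{a,l}Y^r_{a,l}\Big). \tag{5}$$

The variables $\sigma(t)$ are orthonormal. If all tuples in $z$ are light, then (4) gives
$$\mathbb P\{|F(z)|\ge\mu/2\}\le8G/W=2^{-k-2}.$$

Suppose instead that $z$ contains a heavy tuple $t$. Fix everything except the $k$ signs $\sigma_{a,t_a}$. The average of $\sigma(t)F(z)$ over these signs is $e(t)$. Hence at least one of their $2^k$ assignments gives $|F(z)|\ge|e(t)|$. By (4),
$$\mathbb P\{|F(z)|\ge\mu/2\}\ge2^{-k}(1-4/W)\ge2^{-k-1}.$$

Repeat the experiment independently $O(\log(N/\delta))$ times. Flag a cell if $|F(z)|\ge\mu/2$ in at least a fraction $3\cdot2^{-k-3}$ of the repetitions. By Hoeffding's inequality and a union bound, the following holds with high probability: every cell containing a heavy tuple is flagged, and every flagged cell contains a tuple that is not light.

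For each query that has a flagged cell, scan one such cell. This answers every query that has a heavy tuple, with a tuple satisfying $|c(t)|\ge\beta^{K+1}$. The scans and the inner sums in (5) take time $\widetilde O(NG)$. It remains to compute all the values $F(z)$.

**Step 3: The case $k\ge3$.** Take $\beta=\alpha$ and $k_0=\lceil k/2\rceil$. Split row $a$ into $O(N^{\gamma_a})$ buckets of size $O(N^{1-\gamma_a})$, where
$$\gamma_1=1,\qquad\gamma_a=\frac{k/3-1}{k_0-1}\quad(2\le a\le k_0),\qquad\gamma_a=\frac{k/3}{k-k_0}\quad(a>k_0).$$
These numbers lie in $[0,1]$. They sum to $k/3$ over $a\le k_0$, and also over $a>k_0$. Thus $G=O(N^{k/3})$ and $L=\widetilde O(N^{k/3})$.

Split the product in (5) after $a=k_0$. The values $F(z)$ are then the entries of the product of an $O(N^{k/3})\times L$ matrix and an $L\times O(N^{k/3})$ matrix. Forming and multiplying these matrices takes time $\widetilde O(N^{k\omega/3})$. Moreover, $NG=O(N^{2k/3})$ because $k\ge3$, so this term is within the same bound.

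**Step 4: The case $k=2$, reduction to a sparse instance.** Call the indices of row 2 *candidates*. Say that a query $q$ and a candidate $l$ are *linked* if $|c(q,l)|\ge\alpha^{K+1}$.

Consider any set $H$ of $\widetilde O(N^{2/3})$ candidates. Split it into buckets of size at most $\lceil N^{1/3}\rceil$, and apply Step 2 with $\beta=\alpha^{K+1}$. Now (5) is a matrix product with dimensions $N$, $\widetilde O(N^{1/3})$ and $\widetilde O(N^{1/3})$. It splits into $\widetilde O(N^{2/3})$ square products of side $\lceil N^{1/3}\rceil$. Hence, with high probability, all queries linked to $H$ are answered in time $\widetilde O(N^{(2+\omega)/3})$. This is $\widetilde O(N^{2\omega/3})$ since $\omega\ge2$. We use this procedure twice.

First, let $H$ consist of $\lceil12N^{2/3}\log(5N/\delta)\rceil$ independent uniform candidates. With high probability, every query with more than $N^{1/3}/12$ links is linked to $H$. Let $Q_1$ be the set of queries left unanswered. Each of them has at most $N^{1/3}/12$ links. If $Q_1$ is empty, we are done.

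Second, draw $\lceil12N^{1/3}\log(5N/\delta)\rceil$ independent uniform queries from $Q_1$. Find all their links directly, in time $\widetilde O(N^{4/3})$. Let $H$ be the set of candidates found, so that $|H|=\widetilde O(N^{2/3})$. With high probability, $H$ contains every candidate with more than $N^{2/3}/12$ links to $Q_1$. Apply the procedure to this $H$, and let $Q_2\subseteq Q_1$ be the set of queries still unanswered.

No query in $Q_2$ is linked to $H$. Therefore the links in $Q_2\times[N]$ number at most
$$N^{1/3}/12\ \text{ per query},\qquad N^{2/3}/12\ \text{ per candidate},\qquad N^{4/3}/12\ \text{ in total}. \tag{6}$$

**Step 5: The case $k=2$, the sparse instance.** Condition on Step 4. Take $\beta=\alpha$, so that the light pairs are exactly the unlinked ones. Encode each pair by the $D=2\lceil\log_2N\rceil$ binary digits of its two indices. Let $e$ and $e'$ be independent copies of the estimator in Step 1, with $W=128DN^{1/3}$.

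Assign each query in $Q_2$ independently and uniformly to one of $B=\lceil N^{2/3}\rceil$ buckets. Do the same for the candidates, and draw fresh signs. For each of the $B^2$ cells $z$ and each $i\in[D]$, compute
$$F_i(z)=\sum_{t\in z:\ \text{digit }i\text{ of }t\text{ is }1}\sigma(t)e(t)e'(t).$$
From each cell, decode the string whose $i$th digit is 1 exactly when $|F_i(z)|\ge\mu^2/8$. If it encodes a pair, check that pair directly.

Fix a heavy pair $t$ with $t_1\in Q_2$, and let $z$ be its cell. The pair $t$ is decoded unless one of the following events occurs.

(a) Another linked pair lies in $z$. A given pair does so with probability $1/B$ if it shares an index with $t$, and with probability $1/B^2$ otherwise. By (6), this event has probability at most $1/4$.

(b) We have $|e(t)e'(t)|<\mu^2/4$. By (4), this has probability at most $8/W\le1/16$.

(c) For some $i$, the light pairs contribute at least $\mu^2/8$ to $F_i(z)$ in absolute value. The expected size of $z$ is at most $(1+N/B)^2\le4N^{2/3}$. By (4), independence and the orthogonality of the signs, this contribution has second moment at most $16N^{2/3}\mu^4/W^2$. The event thus has probability at most $1024DN^{2/3}/W^2\le1/16$.

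Hence $t$ is decoded with probability at least $1/2$. After $O(\log(N/\delta))$ independent repetitions, every query in $Q_2$ that has a heavy pair is answered with high probability.

To bound the time, let $y_{a,l}=(Y^r_{a,l})_{r\le L}$, and define $y'_{a,l}$ in the same way from the second copy. Then
$$F_i(z)=L^{-2}\operatorname{tr}\big(V_{1,z_1}^\top V_{2,z_2}\big),\qquad V_{a,z_a}=\sum_{l\in z_a}\sigma_{a,l}\,y_{a,l}(y'_{a,l})^\top .$$
Here, in the row to which digit $i$ refers, the sum is restricted to the indices whose digit is 1.

The matrix $V_{a,z_a}$ takes $\lceil|z_a|/L\rceil$ products of $L\times L$ matrices. Since $N^{1/3}\le L=\widetilde O(N^{1/3})$, there are $O(B+N/L)=O(N^{2/3})$ such products for each digit. They cost $\widetilde O(N^{(2+\omega)/3})$ in total. All $B^2$ traces then come from one matrix product with dimensions $B$, $L^2$ and $B$, which costs $\widetilde O(N^{2\omega/3})$. Checking the decoded pairs costs $\widetilde O(N^{4/3})$.

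For every $k\ge2$, the total time is therefore $\widetilde O(N^{k\omega/3})$. A sufficiently large $K=O_k(1/\eta)$ makes the hidden power of $N$ at most $N^\eta$. ∎

### A.3 Proof of Theorem 1

By (3), we have $\tau\le\rho\le\varepsilon$ and $\rho/\Lambda\le1/2$. Put $R=T\tau/2\ge1$ and $\zeta=\tau/(8R)$. The quantities $M$, $(\Lambda/\rho)^\kappa$, $T$, $R$ and $1/\zeta$ are all at most $\Gamma^{O(\kappa)}$.

In Models I and II, let $\bar s_j=s_j$. In Model III, let $\bar s_j$ be the part of the expansion of $s_j$ with $\|r\|_\infty\le M$. In all cases, Assumption 1 gives $\bar s_j\in\operatorname{span}\mathcal D_j$, $\|\bar s_j\|_1\le\lambda$ and $\|s_j\|\le\lambda$, as well as $\|\phi\|\le1$ for $\phi\in\mathcal D_j$. In Model III, it also gives
$$\sup|s_j-\bar s_j|\le\lambda/M^2,\qquad\sup|\partial_l(s_j-\bar s_j)|\le\lambda/M. \tag{7}$$

**Step 1: Uniform concentration.** Let $\mathcal F_j$ be the set of sums of at most $T$ terms $\pm\tau\phi/2$ with $\phi\in\mathcal D_j$. This deterministic set contains every possible iterate, and its members satisfy $\|f\|_1\le R$.

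Let $\mathcal A$ be the event that, for all $j$, $f\in\mathcal F_j$, $\phi\in\mathcal D_j$ and $l\ne j$,
$$|\widehat g_j(f,\phi)-g_j(f,\phi)|\le\zeta,\qquad|\mathbb E_nf^2-\mathbb Ef^2|\le\zeta,\qquad\big|\mathbb E_n|\partial_lf|-\mathbb E|\partial_lf|\big|\le\zeta .$$
In Model II, we also require $\mathbb E_nx_l^2\le2$ for all $l$.

In Models I and III, every function being averaged is bounded by $(R+M)^2$. Furthermore, $|\mathcal D_j|\le(3dM)^k$ and $|\mathcal F_j|\le(2|\mathcal D_j|+1)^T$. Hoeffding's inequality and a union bound give $\mathbb P(\mathcal A)\ge1-\delta/2$ once
$$n\ge C_k(R+M)^4\zeta^{-2}T\log(3dM/\delta).$$

In Model II, $\partial_lf$ is constant. The event $\mathcal A$ therefore holds if every $\mathbb E_nx_jx_l$ is within $\zeta/R^2$ of its mean. By Bernstein's inequality for sub-exponential variables, the same sample size suffices.

This requirement on $n$ follows from $n\ge\Gamma^C\log(d/\delta)$ for a suitable $C=O_k(\kappa)$. From now on, fix a sample in $\mathcal A$.

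**Step 2: Termination.** Consider the potential
$$P_j(f)=J_j(f)+\frac\tau2\|f\|_1\ge0 .$$
Since $0\le\Psi''\le1$, we have $P_j(0)\le\lambda^2/2$ and
$$J_j(f+w\phi)\le J_j(f)+wg_j(f,\phi)+w^2/2 .$$
As $\zeta\le\tau/8$, an update along $\phi$ changes $J_j$ by at most
$$-\frac\tau2|\widehat g_j(f_j,\phi)|+\frac{3\tau^2}{16}.$$

All coefficients are integer multiples of $\tau/2$. A backward update therefore lowers the penalty term by exactly $\tau^2/4$. A forward update raises it by at most $\tau^2/4$, but has $|\widehat g_j(f_j,\phi)|\ge\tau$. In both cases, $P_j$ decreases by at least $\tau^2/16$.

Thus each node makes at most $8\lambda^2/\tau^2<T$ updates, and it becomes inactive within $T$ rounds. Moreover, $J_j(f_j)\le\lambda^2/2$ throughout.

**Step 3: Validity of the search.** We check the second-moment condition of Lemma 2. In Models II and III, Step 2 gives $\|f_j-s_j\|\le\lambda$, and hence $\mathbb E_nf_j^2\le4\lambda^2+\zeta\le5\lambda^2$. Consequently, $\Lambda^2\,\mathbb EU(t)^2$ is at most

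- $4$ in Model I;
- $3(\mathbb E_nf_j^2)(\mathbb E_nx_l^2)\le30\lambda^2$ in Model II;
- $2\mathbb E_nf_j^2+2M^2\le10\lambda^2+2M^2$ in Model III.

The second bound uses the Cauchy–Schwarz inequality and $\mathbb E(\sum_i\xi_iu_i)^4\le3(\sum_iu_i^2)^2$. All three bounds are at most $\Lambda^2$.

In a given round, consider a searching node $j$ with $\max_\phi|\widehat g_j(f_j,\phi)|\ge\rho$, and fix a feature attaining the maximum. Unless this feature is checked directly, each coloring represents it by a tuple with probability at least $k^{-k}$. All $I$ colorings miss it with probability at most $\delta/(4dT)$.

Now take a union bound over the nodes, the rounds and the $TI$ calls to Lemma 2. With probability at least $1-\delta/2$, no such node is ever made inactive. Let $\mathcal B$ be this event, and assume that it holds.

**Step 4: The final iterate.** Write $\widehat s_j=\sum_\phi w_\phi\phi$. When node $j$ became inactive, it had no backward selection, and its search found nothing. Hence, for all $\phi\in\mathcal D_j$,
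$$w_\phi\widehat g_j(\widehat s_j,\phi)\le0,\qquad|\widehat g_j(\widehat s_j,\phi)|<\rho .$$
Expanding $\widehat s_j-\bar s_j$ in the dictionary and using $\mathcal A$ gives
$$\mathbb E\big[\{\Psi'(\widehat s_j)-\Psi'(s_j)\}(\widehat s_j-\bar s_j)\big]\le R\zeta+\lambda(\rho+\zeta)\le2\lambda\rho. \tag{8}$$
The backward updates ensure that $\|\widehat s_j\|_1$ enters this bound only through the sampling error $\zeta$.

**Step 5: From the scores to their derivatives.** Put $u=\widehat s_j-\bar s_j$, and note that $A\sqrt{\lambda\rho}=\varepsilon/4$.

*Model I.* This part follows the idea of Klivans and Meka (2017). Since $|s_j|\le\lambda$,
$$|\tanh\widehat s_j-\tanh s_j|\ge e^{-2\lambda-2}\min(|u|,1).$$
Thus (8) gives $\mathbb E\min(u^2,|u|)\le v$, where $v=2\lambda\rho e^{2\lambda+2}\le1$. Splitting at $|u|=1$ yields $\mathbb E|u|\le\sqrt v+v\le2\sqrt v$.

Flipping one coordinate changes $p$ by a factor of at most $e^{2\lambda}$. Every function $f$ on the cube therefore satisfies
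$$\mathbb E|\partial_lf|\le\frac{1+e^{2\lambda}}2\,\mathbb E|f|\le e^{2\lambda}\mathbb E|f|. \tag{9}$$
Hence both $\mathbb E|u|$ and $\mathbb E|\partial_lu|$ are at most $2e^{2\lambda}\sqrt v\le8e^{3\lambda}\sqrt{\lambda\rho}=\varepsilon/4$.

*Model II.* Here (8) reads $\|u\|^2\le2\lambda\rho$. The function $u$ is linear, and $\operatorname{Var}(X_l\mid X_{-l})=1/\Theta_{ll}\ge1/\lambda$. Hence $|\partial_lu|\le\sqrt\lambda\,\|u\|$. Both $\mathbb E|u|$ and $|\partial_lu|$ are at most $2\lambda\sqrt{\lambda\rho}=\varepsilon/4$.

*Model III.* By (7) and (8), $\|u\|^2\le2\lambda\rho+\lambda M^{-2}\|u\|$, so
$$\|u\|\le\sqrt{2\lambda\rho}+\lambda/M^2 .$$
Relative to the uniform law on the circle, the conditional density of $X_l$ given $X_{-l}$ lies between $e^{-2\lambda}$ and $e^{2\lambda}$. As a function of $x_l$, $u$ is a trigonometric polynomial of degree at most $M$. Parseval's identity, applied conditionally on $X_{-l}$, gives $\|\partial_lu\|\le Me^{2\lambda}\|u\|$.

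Combining this with (7), both $\mathbb E|\widehat s_j-s_j|$ and $\mathbb E|\partial_l(\widehat s_j-s_j)|$ are at most
$$Me^{2\lambda}\sqrt{2\lambda\rho}+\frac{2\lambda e^{2\lambda}}M\le\frac\varepsilon4+\frac\varepsilon4 .$$

The error bounds of the theorem thus hold on $\mathcal A\cap\mathcal B$, which has probability at least $1-\delta$.

**Step 6: Running time.** Each $f_j$ has at most $T$ terms. Evaluating the residuals on the sample, making the backward selections and computing $\widehat\Omega$ take total time $d\operatorname{poly}(n,M,T)$.

Once the residuals are stored, $U$ can be sampled in time $O(nN)$, and each $c(t)$ can be computed in time $O(n)$. There are $TI$ calls to Lemma 2, each with $N=3dM$. For sufficiently large $C=O_k(\kappa)$, the quantities $M$, $T$, $I$, $(\Lambda/\rho)^\kappa$ and $\log(4NTI/\delta)$ are all at most $n$. The total time is therefore $O(d^{k\omega/3+\eta}n^{c_k})$. ∎

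### A.4 Proofs of Theorems 2 and 3

On the event $\mathcal A\cap\mathcal B$, for all $j\ne l$,
$$|\widehat\Omega_{jl}-\Omega_{jl}|\le\big|\mathbb E_n|\partial_l\widehat s_j|-\mathbb E|\partial_l\widehat s_j|\big|+\mathbb E|\partial_l\widehat s_j-\partial_ls_j|\le\zeta+\frac\varepsilon2\le\varepsilon .$$
This proves Theorem 2. On the same event, every non-edge has $\widehat\Omega_{jl}\le\varepsilon$. Under the hypothesis of Theorem 3, every edge has $\widehat\Omega_{jl}>\varepsilon$. Hence $\widehat{\mathcal E}=\mathcal E$. ∎

## References

Ahle, T. D., R. Pagh, I. Razenshteyn, and F. Silvestri (2016). On the complexity of inner product similarity join. *PODS*.

Alman, J. (2019). An illuminating algorithm for the light bulb problem. *SOSA*.

Alman, J., R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, and R. Zhou (2025). More asymmetry yields faster matrix multiplication. *SODA*.

Alman, J. and H. Zhang (2023). Generalizations of matrix multiplication can solve the light bulb problem. *FOCS*.

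Alon, N., R. Yuster, and U. Zwick (1995). Color-coding. *Journal of the ACM*, **42**.

Baptista, R., R. Morrison, O. Zahm, and Y. Marzouk (2024). Learning non-Gaussian graphical models via Hessian scores and triangular transport. *Journal of Machine Learning Research*, **25**.

Besag, J. (1975). Statistical analysis of non-lattice data. *The Statistician*, **24**.

Bresler, G. (2015). Efficiently learning Ising models on arbitrary graphs. *STOC*.

Cai, T., W. Liu, and X. Luo (2011). A constrained $\ell_1$ minimization approach to sparse precision matrix estimation. *Journal of the American Statistical Association*, **106**.

Chandrasekaran, G. and A. Klivans (2024). Learning the Sherrington–Kirkpatrick model even at low temperature. arXiv:2411.11174.

Dhillon, I., P. Ravikumar, and A. Tewari (2011). Nearest neighbor based greedy coordinate descent. *NeurIPS*.

Gaitonde, J., A. Moitra, and E. Mossel (2025). Bypassing the noisy parity barrier: learning higher-order Markov random fields from dynamics. *STOC*.

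Hamilton, L., F. Koehler, and A. Moitra (2017). Information theoretic properties of Markov random fields, and their algorithmic applications. *NeurIPS*.

Hyvärinen, A. (2005). Estimation of non-normalized statistical models by score matching. *Journal of Machine Learning Research*, **6**.

Karppa, M., P. Kaski, and J. Kohonen (2018). A faster subquadratic algorithm for finding outlier correlations. *ACM Transactions on Algorithms*, **14**.

Klivans, A. and R. Meka (2017). Learning graphical models using multiplicative weights. *FOCS*.

Lin, L., M. Drton, and A. Shojaie (2016). Estimation of high-dimensional graphical models using regularized score matching. *Electronic Journal of Statistics*, **10**.

Meinshausen, N. and P. Bühlmann (2006). High-dimensional graphs and variable selection with the Lasso. *The Annals of Statistics*, **34**.

Pagh, R. (2013). Compressed matrix multiplication. *ACM Transactions on Computation Theory*, **5**.

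Peixoto, T. P. (2024). Scalable network reconstruction in subquadratic time. arXiv:2401.01404.

Santhanam, N. and M. Wainwright (2012). Information-theoretic limits of selecting binary graphical models in high dimensions. *IEEE Transactions on Information Theory*, **58**.

Smedira, D., A. Jayakumar, S. Misra, M. Vuffray, and A. Lokhov (2026). Finite sample bounds for learning with score matching. arXiv:2605.14168.

Sun, S., M. Kolar, and J. Xu (2015). Learning structured densities via infinite dimensional exponential families. *NeurIPS*.

Temlyakov, V. (2000). Weak greedy algorithms. *Advances in Computational Mathematics*, **12**.

Valiant, G. (2015). Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. *Journal of the ACM*, **62**.

Valiant, L. (1988). Functionality in neural nets. *COLT*.

Vuffray, M., S. Misra, A. Lokhov, and M. Chertkov (2016). Interaction screening: efficient and sample-optimal learning of Ising models. *NeurIPS*.

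Wang, Y., C. Liu, X. He, and J. Wang (2025). Nonparametric learning of heterogeneous graphical model on network-linked data. arXiv:2507.01473.

Wu, S., S. Sanghavi, and A. Dimakis (2019). Sparse logistic regression learns all discrete pairwise graphical models. *NeurIPS*.

Xu, Z., Z. Song, and A. Shrivastava (2021). Breaking the linear iteration cost barrier for some well-known conditional gradient methods using MaxIP data-structures. *NeurIPS*.

Zhao, P. and B. Yu (2007). Stagewise Lasso. *Journal of Machine Learning Research*, **8**.
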